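\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\leak}{\mathrm{leak}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\algbox}[1]{\begin{center}\fbox{\begin{minipage}{0.93\textwidth}#1\end{minipage}}\end{center}}

\begin{document}
\title{\bf Multicriteria Paths and Steiner Trees in Undirected Graphs:\\
Polylogarithmic Guarantees in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study network design with many cost functions. The basic problem is the following: given an undirected graph on $n$ nodes, two nodes $s$ and $t$, and $\ell$ cost functions with a budget on each, find an $s$-$t$ path that respects every budget. The number $\ell$ is part of the input. The min-max form of this problem is known as robust shortest path. Polylogarithmic guarantees for it were known only in quasi-polynomial time or on restricted classes of graphs. We obtain one in polynomial time on all undirected graphs.

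First, we turn the pairing technique of Marathe et al.\ for bicriteria network design into a semidefinite relaxation. Second, we round this relaxation with a randomized algorithm that exceeds no budget by more than a factor $O(\log^6 n\log\ell)$. Finally, we obtain the same guarantee for minimizing any monotone symmetric norm of the cost vector of a path, and we extend the budgeted result to generalized Steiner trees with one more logarithmic factor.
\end{abstract}

\noindent{\bf Keywords:} Approximation algorithms, Multicriteria optimization, Robust shortest path, Network design.

\section{Motivation}\label{sec:motivation}

A route through a network is seldom judged by one number. Its edges may consume many separate resources. Their costs may depend on which of many scenarios occurs, and the route may have to be fixed before the scenario is known \cite{KY97}. A route may also burden several parties, none of whom should bear too much. In these settings the number of cost functions grows with the instance, so neither a running time exponential in that number nor a guarantee linear in it is of much use.

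Formally, a \emph{multicriteria problem} consists of an undirected graph $G=(V,E)$ on $n\ge2$ nodes, with parallel edges allowed, cost functions $c_1,\dots,c_\ell:E\to\mathbb{Q}_{\ge0}$ with $\ell\ge2$, budgets $B_1,\dots,B_\ell$, and a class of feasible subgraphs. We consider two classes: $s$-$t$ paths, and \emph{generalized Steiner trees}, that is, forests that connect each of $k$ given pairs of nodes. An \emph{$\alpha$-approximation algorithm} either returns a feasible subgraph $F$ with $c_i(F)\le\alpha B_i$ for all $i$, or correctly reports that no feasible subgraph meets all the budgets. The \emph{min-max} form has no budgets and asks to minimize $\max_i c_i(F)$.

Whether the min-max path problem has a polylogarithmic approximation is a long-standing question. Li, Xu and Zhang \cite{LXZ24} answered it in quasi-polynomial time. We answer it in polynomial time for undirected graphs. Our method does not apply to directed graphs.

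Section~\ref{sec:previous} reviews earlier work and Section~\ref{sec:contributions} states our results. Section~\ref{sec:hardness} recalls the known obstacles. Section~\ref{sec:formulations} sets up the relaxation, Section~\ref{sec:elimination} develops the rounding tool, and Section~\ref{sec:paths} gives the algorithm for paths. Section~\ref{sec:extensions} treats norms and Steiner trees, and Section~\ref{sec:concluding} lists open problems.

\section{Previous Work}\label{sec:previous}

\subsection{General Graphs}

Marathe, Ravi, Sundaram, Ravi, Rosenkrantz and Hunt \cite{MR+98} developed a general theory of network design with two criteria. Their algorithm for diameter-constrained Steiner trees merges clusters in pairs for logarithmically many phases. Its analysis pairs up the cluster centers along edge-disjoint paths of an optimal solution, following \cite{RM+93}.

For fixed $\ell$, the path problem has an approximation scheme \cite{Ha92,PY00}. For unbounded $\ell$, minimizing the sum of the cost functions gives ratio $\ell$ (see the survey \cite{ABV09}). Kasperski and Zieli\'nski \cite{KZ18} obtained ratio $\tilde O(\sqrt n)$ from the flow relaxation. Li, Xu and Zhang \cite{LXZ24} obtained $O(\log n\log\ell)$ in quasi-polynomial time. Makarychev, Ovsiankin and Tani \cite{MOT24} gave quasi-polynomial-time polylogarithmic approximations for $p$-norm versions of shortest path and group Steiner tree. These path algorithms also handle directed graphs. We know of no earlier polynomial-time algorithm for general undirected graphs whose ratio is subpolynomial in both $n$ and $\ell$.

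More is known when the subgraph must span all nodes. Chekuri, Vondr\'ak and Zenklusen \cite{CVZ10} obtained $O(\log\ell/\log\log\ell)$ for spanning trees. Taziki and Vakilian \cite{TV26} recently obtained $O(\log k\log\ell)$ for $k$-edge-connected spanning subgraphs.

\subsection{Treewidth-Bounded Graphs}

On graphs of bounded treewidth, the guarantee of \cite{LXZ24} is achieved in polynomial time. Series-parallel graphs are also treated in \cite{MOT24}. These algorithms round along a recursive decomposition of the graph.

\section{Our Contributions}\label{sec:contributions}

Table 1 summarizes our results. All our algorithms are randomized, always meet their guarantees, and run in expected polynomial time.

\begin{center}
{\small
\begin{tabular}{|l|c|c|c|}\hline
Problem & Earlier, polynomial & Earlier, quasi-polynomial & This paper\\ \hline
Path, budgets or min-max & $\min\{\ell,\tilde O(\sqrt n)\}$ & $O(\log n\log\ell)$ & $O(\log^6n\log\ell)$\\ \hline
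Path, symmetric norm & $\ell$ & polylog for $p$-norms & $O(\log^6n\log\ell)$\\ \hline
Generalized Steiner tree & $O(\ell)$ & polylog for Steiner trees & $O(\log^6n\log\ell\,\log k\ell)$\\ \hline
\end{tabular}}

\smallskip
{\bf Table 1. Performance guarantees in undirected graphs.}
\end{center}

First, we apply the pairing phases of \cite{MR+98} to the nodes of the unknown optimal path. The pairs form a tree of logarithmic depth that can be routed along the path with logarithmic congestion. Small depth implies a quadratic inequality between each cost function and the Laplacian of this tree. The same tree serves all $\ell$ cost functions, and the inequalities are linear in the path and the tree. They therefore define a semidefinite relaxation.

Second, we round the relaxation. We build a weighted graph of shortcuts, each of which is a random walk in $G$, and show that the costs of these walks have small exponential moments. The construction takes $O(\log n)$ phases. The main point is that the moment bound deteriorates essentially additively from phase to phase. A constant-factor loss per phase would give only a polynomial guarantee.

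Finally, we treat symmetric norms by letting the relaxation split each cost function in two. We treat generalized Steiner trees by merging clusters, again as in \cite{MR+98}.

The rounding draws on several known ideas. Building a well-conducting graph from single-commodity flows chosen by random projection is the cut-matching method of Khandekar, Rao and Vazirani \cite{KRV09}; see also \cite{AK07}. We drive it by Blackwell's approachability argument \cite{Bl56}. The perturbation estimate for eliminating nodes of a balanced digraph follows the methods of Cohen et al.\ \cite{CK+18}, and its use for exponential moments is in the spirit of Khas'minskii's lemma \cite{Kh59}. Halving a diagonal regularizer over logarithmically many phases appears in spectral sparsification \cite{KL+14}. Shortcuts that lower effective resistances appear in \cite{AO15}. We prove what we need from these methods below.

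\section{Hardness Results}\label{sec:hardness}

We recall two known obstacles. Neither is used in our proofs.

\begin{fact}[\cite{KZ09}]\label{fact:hard}
Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\mathrm{polylog}\,n})$, the min-max path problem has no polynomial-time $\log^{1-\epsilon}\ell$-approximation for any $\epsilon>0$, even on series-parallel graphs.
\end{fact}

A simple path between the two terminals of a series-parallel graph never traverses an edge backwards, so this bound holds for undirected graphs too.

The second obstacle is the gap of the flow relaxation \cite{KZ18,LXZ24}. Join $s$ and $t$ by $q$ disjoint paths of $q$ edges each. Let $c_i$ be $1$ on the edges of the $i$th path and $0$ elsewhere. Sending $1/q$ units along each path meets unit budgets, yet every path costs $q=\Omega(\sqrt n)$ under some criterion. Here the $i$th cost sits in a region that the flow rarely enters. Our relaxation forbids such regions.

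\section{Multicriteria Formulations: Properties}\label{sec:formulations}

\subsection{Budgets and the Min-Max Objective}

\begin{claim}\label{cl:minmax}
An $\alpha$-approximation algorithm for the budgeted form gives a $2\alpha$-approximation algorithm for the min-max form.
\end{claim}

\begin{proof}
Let $B$ be least such that the edges with $\max_ic_i(e)\le B$ contain a feasible subgraph. Then $B\le OPT\le nB$. Run the algorithm with all budgets equal to $B,2B,4B,\dots$ and stop at the first success. This occurs at a budget of at most $2\,OPT$.
\end{proof}

Given budgets, we delete each edge that exceeds a budget by itself, drop the criteria with budget zero, and divide each remaining $c_i$ by $B_i$. We call the resulting instance \emph{normalized}. Its budgets equal $1$ and its edge costs lie in $[0,1]$.

\subsection{A Semidefinite Relaxation}

Let $s\ne t$, and put $h=\lceil\log_2n\rceil$ and $\Gamma=4h^2$. A flow is \emph{within} $x\in\mathbb{R}^E_{\ge0}$ if, on each edge $e$, the amounts it sends in the two directions total at most $x_e$.

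\begin{definition}
A \emph{fractional path} consists of
\begin{enumerate}
\item capacities $x\in\mathbb{R}^E_{\ge0}$ with $\sum_ex_e\le n$;
\item a unit flow $f$ from $s$ to $t$ within $x$;
\item a demand $D(u,v)\ge0$ for each unordered pair of distinct nodes, and a flow $g^{uv}$ of that value between $u$ and $v$, such that the sum of all these flows is within $x$.
\end{enumerate}
\end{definition}

Fractional paths form a rational polytope of polynomial size. Every unit of demand uses an edge, so the total demand is at most $n$. For $\phi:V\to\mathbb{R}$ and a nonnegative cost function $c$, write $|\phi|^2=\sum_v\phi(v)^2$ and
\begin{align*}
\cE_D(\phi)&=\sum_{\{u,v\}}D(u,v)\,(\phi(u)-\phi(v))^2, &
T(\phi)&=\cE_D(\phi)+\phi(s)^2+\tfrac1n|\phi|^2,\\
M_c(\phi)&=\sum_{e=\{u,v\}}c(e)\,x_e\,(\phi(u)^2+\phi(v)^2).
\end{align*}
We call $c$ \emph{admissible} for the fractional path if
\[
c(e)x_e\le x_e\ \text{ for all }e,\qquad\text{and}\qquad M_c(\phi)\le\Gamma\,T(\phi)\ \text{ for all }\phi .
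\]
In the example of Section~\ref{sec:hardness}, with $x\equiv1/q$, the indicator $\phi$ of the inner nodes of the $i$th path has $M_{c_i}(\phi)\ge1$ and $T(\phi)\le3/q$. So $c_i$ is not admissible there for large $q$.

\begin{claim}\label{cl:pairing}
For every simple $s$-$t$ path $P$ there is a fractional path, with $x$ the indicator of $P$, such that every $c$ with $c(P)\le1$ satisfies $M_c(\phi)\le\Gamma\,(T(\phi)-\frac1n|\phi|^2)$ for all $\phi$.
\end{claim}

\begin{proof}
Let $f$ follow $P$. Initially every node of $P$ is a center. In each phase, list the centers in order along $P$ and pair the first with the second, the third with the fourth, and so on. The later node of each pair ceases to be a center. After $h$ phases only $s$ is left.

Give each pair demand $1/h$ and route it along $P$. The subpaths used in one phase are edge-disjoint, so the total flow is within $x$. Every node $v$ of $P$ is joined to $s$ by a chain of at most $h$ pairs. By Cauchy--Schwarz, $(\phi(v)-\phi(s))^2\le h^2\cE_D(\phi)$, and hence $\phi(v)^2\le2h^2(\cE_D(\phi)+\phi(s)^2)$. Finally, $M_c(\phi)\le2c(P)\max_{v\in P}\phi(v)^2$.
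\end{proof}

\begin{lemma}\label{lem:solve}
Given a list of cost functions with values in $[0,1]$, we can in polynomial time either find a fractional path for which all are admissible, or conclude that no simple $s$-$t$ path costs at most $1$ under all of them.
\end{lemma}

\begin{proof}
The matrix of the form $M_c-\Gamma T$ is an affine function of $(x,D)$. Its largest eigenvalue, maximized over the list, is therefore a convex function on the polytope of fractional paths. If a path as in the statement exists, the minimum of this function is at most $-\Gamma/n$, by Claim~\ref{cl:pairing}. The ellipsoid method \cite{GLS88} finds a rational point of the polytope whose value is within $\Gamma/n$ of the minimum. We then test whether that value is at most $0$.
\end{proof}

\section{Vertex Elimination}\label{sec:elimination}

Fix a fractional path, an admissible cost function $c$, and parameters $\beta\ge1$ and $0<\theta\le1$. The function $c$ enters only the analysis. The cost of a walk counts edges with multiplicity.

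We add a node $o$ that is not in $G$, called the \emph{ground}. A \emph{test function} is a real function on $V\cup\{o\}$ that vanishes at $o$.

\begin{definition}
A \emph{link system} $H$ gives a weight $w(u,v)\ge0$ to each unordered pair of distinct nodes of $V\cup\{o\}$. If $u,v\in V$ and $w(u,v)>0$, it also specifies a random walk $W_{uv}$, by which we mean any probability distribution on walks from $u$ to $v$ in $G$. The walk $W_{vu}$ is its reverse. We write $|H|$ for the total weight, and
\[
\leak(H)=\sum_{v\in V}w(v,o),\qquad \cE_H(\phi)=\sum_{\{u,v\}}w(u,v)(\phi(u)-\phi(v))^2 .
\]
The \emph{excess matrix} has entries $\Delta_H(u,v)=w(u,v)\,(\E\,e^{\theta c(W_{uv})}-1)$ where $W_{uv}$ is defined, and $0$ elsewhere. We say that
\begin{itemize}
\item $H$ is \emph{strong} if $T(\phi)\le\beta\,\cE_H(\phi)$ for all test functions $\phi$;
\item $H$ is \emph{$\delta$-light} if $\phi^{\top}\Delta_H\chi\le\delta\sqrt{\cE_H(\phi)\cE_H(\chi)}$ for all test functions $\phi,\chi$.
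\end{itemize}
\end{definition}

The matrix $\Delta_H$ is nonnegative, and taking absolute values of a test function does not increase $\cE_H$. So it suffices to check lightness on nonnegative test functions.

The next procedure superimposes a flow on half of a strong link system and then eliminates all nodes outside a set $Z$. The flow makes the new links cross a prescribed cut. The old links keep the new ones light.

\algbox{{\sc Procedure Eliminate}$(H,Z,g)$:
\begin{itemize}
\item \emph{Input:} $H$ - a strong link system; $Z\subseteq V\cup\{o\}$ - a set containing $o$; $g$ - a flow in $G$ within $x$ that is conserved at every node of $I=V\setminus Z$.
\item
\begin{enumerate}
\item Form a digraph on $V\cup\{o\}$. For each ordered pair $(u,v)$ with $w(u,v)>0$, add a \emph{link arc} of weight $w(u,v)/2$; it carries $W_{uv}$ if $u,v\in V$. For each direction of each edge used by $g$, add an \emph{edge arc} that carries the edge and whose weight is the flow in that direction. At each $v\in I$ the entering and leaving weights are equal; call this value $d(v)$.
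\item An \emph{excursion} is a nonempty directed walk with both ends in $Z$ and all inner nodes in $I$. Its weight is the product of its arc weights, divided by the product of $d(v)$ over its visits to inner nodes. Let $N(y,z)$ be the total weight of the excursions from $y$ to $z$.
\item For distinct $y,z\in Z$ put $w'(y,z)=(N(y,z)+N(z,y))/2$. All other weights are $0$.
\item For $y,z\ne o$, define $W'_{yz}$ as follows. Choose an excursion from $y$ to $z$ or from $z$ to $y$, with probability proportional to its weight. Concatenate independent samples of the walks carried by its arcs, and reverse the result if necessary.
\end{enumerate}
\item \emph{Output:} The link system $H'$ with weights $w'$ and walks $W'$.
\end{itemize}}

Let $A(u,v)$ be the total weight of the arcs from $u$ to $v$. Write $\mathrm{out}(u)$ and $\mathrm{in}(u)$ for the row and column sums of $A$, and put $\Lambda=\mathrm{diag}(d)-A_{II}$.

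Since $H$ is strong, $\cE_H$ is positive definite, so every node is connected to $o$ by links of positive weight. Hence the series $\Lambda^{-1}=\sum_{j\ge0}(\mathrm{diag}(d)^{-1}A_{II})^j\,\mathrm{diag}(d)^{-1}$ converges, and
\[
N=A_{ZZ}+A_{ZI}\Lambda^{-1}A_{IZ}.
\]

\begin{claim}\label{cl:conserve}
The row and column sums of $N$ at each $y\in Z$ are $\mathrm{out}(y)$ and $\mathrm{in}(y)$. Moreover:
\begin{enumerate}
\item[(a)] $\leak(H')\le\leak(H)/2$ and $|H'|\le(|H|+n)/2$.
\item[(b)] If $g$ sends a net amount $F$ out of $Z^+\subseteq Z$, then the links of $H'$ between $Z^+$ and $Z\setminus Z^+$ have total weight at least $F/2$.
\end{enumerate}
\end{claim}

\begin{proof}
Balance at the nodes of $I$ gives $\Lambda\mathbf1=A_{IZ}\mathbf1$ and $\mathbf1^\top\Lambda=\mathbf1^\top A_{ZI}$. Substituting these into the formula for $N$ gives the row and column sums.

For (a), note that $\mathrm{out}(o)=\mathrm{in}(o)=\leak(H)/2$, and that the entries of $A$ sum to at most $|H|+n$.

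For (b), the link arcs come in opposite pairs of equal weight, so $\sum_{y\in Z^+}(\mathrm{out}(y)-\mathrm{in}(y))=F$. The left side equals $N(Z^+,Z\setminus Z^+)-N(Z\setminus Z^+,Z^+)$. Thus $N(Z^+,Z\setminus Z^+)\ge F$.
\end{proof}

For a test function $\phi$, define
\begin{equation}\label{eq:norm}
\|\phi\|^2=\tfrac12\sum_{u,v}A(u,v)(\phi(u)-\phi(v))^2=\sum_u\tfrac{\mathrm{out}(u)+\mathrm{in}(u)}2\,\phi(u)^2-\phi^\top A\phi .
\end{equation}
Counting only the link arcs gives $\cE_H(\phi)\le2\|\phi\|^2$. We also define two test functions $\phi^{\to}$ and $\phi^{\gets}$. Both agree with $\phi$ on $Z$, and on $I$ they are
\[
\phi^{\to}_I=\Lambda^{-1}A_{IZ}\,\phi_Z,\qquad (\phi^{\gets}_I)^\top=\phi_Z^\top A_{ZI}\Lambda^{-1}.
\]

\begin{claim}\label{cl:energy}
$\|\phi^\to\|^2=\|\phi^\gets\|^2=\cE_{H'}(\phi)$. If $\psi$ vanishes on $Z$, then $\|\psi\|^2=\psi_I^\top\Lambda\psi_I$.
\end{claim}

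\begin{proof}
The vector $A\phi^\to$ equals $d(u)\phi^\to(u)$ at each $u\in I$, and equals $N\phi_Z$ on $Z$. So the terms with $u\in I$ cancel on the right side of (\ref{eq:norm}). By Claim~\ref{cl:conserve}, what remains is
\[
\sum_{y\in Z}\tfrac{\mathrm{out}(y)+\mathrm{in}(y)}2\,\phi(y)^2-\phi_Z^\top N\phi_Z=\tfrac12\sum_{y,z\in Z}N(y,z)(\phi(y)-\phi(z))^2=\cE_{H'}(\phi).
\]
Transposing $A$ gives the statement for $\phi^\gets$. The last assertion is immediate from (\ref{eq:norm}).
\end{proof}

Since this is an exact identity, no constant factor multiplies $\delta$ in the next lemma.

\begin{lemma}\label{lem:light}
Let $H$ be strong and $\delta$-light, and suppose that $\bar\delta=\delta+4\theta\Gamma\beta$ is less than $1$. Then $H'$ is $\bar\delta/(1-\bar\delta)$-light.
\end{lemma}

\begin{proof}
For an arc $a$ carrying the walk $W_a$, put $z_a=\E\,e^{\theta c(W_a)}-1$. Put $z_a=0$ for arcs incident with $o$. Let $\Delta(u,v)$ be the sum of $\mathrm{weight}(a)\,z_a$ over the arcs from $u$ to $v$. We first show that, for nonnegative test functions,
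\begin{equation}\label{eq:delta}
\phi^\top\Delta\chi\le\bar\delta\,\|\phi\|\,\|\chi\| .
\end{equation}
The link arcs contribute $\frac12\phi^\top\Delta_H\chi\le\delta\|\phi\|\|\chi\|$. An edge $e$ used by $g$ has $x_e>0$, so $c(e)\le1$ and $e^{\theta c(e)}-1\le2\theta c(e)$. By Cauchy--Schwarz, and because $g$ is within $x$, the edge arcs contribute at most $2\theta\sqrt{M_c(\phi)M_c(\chi)}$. Admissibility and strength give
\[
M_c(\phi)\le\Gamma\,T(\phi)\le\Gamma\beta\,\cE_H(\phi)\le2\Gamma\beta\|\phi\|^2 ,
\]
and likewise for $\chi$. This proves (\ref{eq:delta}).

Let $K$ be the matrix $\Lambda^{-1}$, padded with zero rows and columns on $Z$. Let $\chi\ge0$ and $\psi=K\Delta\chi$. Then $\psi$ is nonnegative and vanishes on $Z$. By Claim~\ref{cl:energy} and (\ref{eq:delta}), $\|\psi\|^2=\psi^\top\Delta\chi\le\bar\delta\|\psi\|\|\chi\|$. Therefore
\begin{equation}\label{eq:contract}
\|K\Delta\chi\|\le\bar\delta\,\|\chi\| .
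\end{equation}

Let $\Delta_N(y,z)$ be the sum, over the excursions $(a_1,\dots,a_m)$ from $y$ to $z$, of the weight of the excursion times $\prod_j(1+z_{a_j})-1$. The samples along an excursion are independent. Hence $\Delta_{H'}(y,z)=(\Delta_N(y,z)+\Delta_N(z,y))/2$ for distinct $y,z\in Z\setminus\{o\}$.

Expand $\prod_j(1+z_{a_j})-1$ as a sum over nonempty sets of marked positions, and group the terms of $\phi_Z^\top\Delta_N\chi_Z$ by the number $r$ of marks. For $\phi,\chi\ge0$ all terms are nonnegative, so the rearrangement is valid. Each marked arc contributes a factor $\Delta$. Summing over the part before the first mark gives $\phi^\gets$. Summing over the part between two consecutive marks gives $K$. Summing over the part after the last mark gives $\chi^\to$. Thus, by (\ref{eq:delta}) and (\ref{eq:contract}),
\[
\phi_Z^\top\Delta_N\chi_Z=\sum_{r\ge1}(\phi^\gets)^\top\Delta\,(K\Delta)^{r-1}\chi^\to\le\sum_{r\ge1}\bar\delta^{\,r}\,\|\phi^\gets\|\,\|\chi^\to\| .
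\]
By Claim~\ref{cl:energy}, the right side is $\frac{\bar\delta}{1-\bar\delta}\sqrt{\cE_{H'}(\phi)\cE_{H'}(\chi)}$. The same bound holds with $\phi$ and $\chi$ exchanged. Averaging the two bounds proves the lemma.
\end{proof}

\section{Multicriteria Paths}\label{sec:paths}

We begin with an outline. Suppose we had a strong, light link system with small leak. Eliminating all nodes except $s$, $t$ and $o$, with the flow $f$, would then give a light link from $s$ to $t$, and a sample of its walk would solve the problem.

A strong and light system is easy to find if the leak may be large: join every node to the ground. Each elimination halves the leak and nearly preserves lightness, but its output need not be strong. We restore strength by averaging many eliminations of the same system, with suitably chosen sets $Z$ and flows $g$. After $O(\log n)$ such phases the leak is small.

Put $\epsilon=1/(128n)$. The following claim selects the sets $Z$ and fixes the value of $\beta$.

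\begin{claim}\label{cl:separate}
There is an integer $\beta=O(\log^2n)$, at least $32$ and depending only on $n$, with the following property. Let $p_v$, $v\in V$, be rational vectors and let $p_o=0$. Put
\[
Q=\sum_{\{u,v\}}D(u,v)\,|p_u-p_v|^2,\qquad \sigma=\sum_v|p_v|^2 .
\]
In expected polynomial time we can find disjoint sets $Z^+\subseteq V$ and $Z^-\subseteq V\cup\{o\}$ with $o\in Z^-$, for which some $\rho\ge0$ satisfies
\[
|p_u-p_v|\ge\rho\ \text{ for all }u\in Z^+,\ v\in Z^-,\qquad \tfrac12\rho^2D(Z^+,Z^-)\ge(Q-\epsilon\sigma)/\beta .
\]
Here $D(Z^+,Z^-)$ is the total demand between the two sets.
\end{claim}

\begin{proof}
If $Q\le\epsilon\sigma$, take $Z^+=\emptyset$ and $Z^-=\{o\}$. Assume otherwise. Pairs with $|p_u-p_v|^2\le\epsilon\sigma/n$ contribute at most $\epsilon\sigma$ to $Q$, and all pairs have $|p_u-p_v|^2\le2\sigma$. So there is a power of two $r$ for which the total demand $D_r$ of the pairs with $r\le|p_u-p_v|<2r$ satisfies $r^2D_r\ge(Q-\epsilon\sigma)/O(\log n)$.

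Let $\xi$ be a vector of independent uniform signs, and put $\psi(v)=\langle p_v,\xi\rangle$. Call $\xi$ \emph{good} if
\[
(\psi(u)-\psi(v))^2\le(4h+8)\,|p_u-p_v|^2\quad\text{for all }u,v\in V\cup\{o\}.
\]
By Hoeffding's inequality, $\xi$ fails to be good with probability at most $2n^2e^{-2h-4}\le1/16$.

Divide the real line into cells $[jr/4,(j+1)r/4)$, $j\in\mathbb{Z}$. Color the cells $j=-1$ and $j=0$ blue, and color every other cell red or blue by an independent fair coin. Let $Z^+$ consist of the nodes whose value $\psi(v)$ lies in a red cell. Let $Z^-$ consist of $o$ and the nodes whose cell and both adjacent cells are blue. The values of $\psi$ on $Z^+$ and on $Z^-$ differ by at least $r/4$. For good $\xi$ we may therefore take $\rho^2=r^2/(16(4h+8))$.

Consider a pair $\{u,v\}$ counted in $D_r$, and let $X=\psi(u)-\psi(v)$. We have $\E X^2\ge r^2$ and $\E X^4\le3(\E X^2)^2$. The Paley--Zygmund inequality gives $|X|>r/2$ with probability at least $3/16$. So with probability at least $1/8$, $\xi$ is good and $|X|>r/2$. In that case the indices of the two cells differ by at least $2$, and one of the nodes, say $u$, lies outside the cells $-1$ and $0$. The coins then put $u$ in $Z^+$ and $v$ in $Z^-$ with probability at least $1/16$.

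Let $D'$ be the part of $D_r$ that lies between $Z^+$ and $Z^-$ if $\xi$ is good, and let $D'=0$ otherwise. We have shown that $\E D'\ge D_r/128$. Since $D'\le D_r$, we get $D'\ge D_r/256$ with probability at least $1/256$. We repeat the experiment until this happens. Then $\rho^2D(Z^+,Z^-)\ge(Q-\epsilon\sigma)/O(\log^2n)$.
\end{proof}

We identify quadratic forms on test functions with symmetric $V\times V$ matrices. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_F$ for the Frobenius inner product and norm. The \emph{negative part} of a symmetric matrix $S$ is the positive semidefinite matrix $Y$ obtained by replacing each eigenvalue $\lambda$ by $\max(-\lambda,0)$. Then $S+Y$ is the positive semidefinite matrix nearest to $S$ in the Frobenius norm. Put
\[
R=(5n^2/\epsilon)^2,\qquad J=2h+2,\qquad \theta=\frac1{32\,\Gamma\beta\,(J+1)^2},\qquad \alpha=\frac{\lceil\log_2(4\ell+4)\rceil}{\theta}.
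\]
Thus $\alpha=O(\log^6n\log\ell)$.

\algbox{{\sc Procedure Strengthen}$(H)$:
\begin{itemize}
\item \emph{Input:} $H$ - a strong link system with $|H|\le n^2$.
\item
\begin{enumerate}
\item Let $S_0=0$. For $\tau=1,\dots,R$ do
\begin{enumerate}
\item Let $Y_{\tau-1}$ be the negative part of $S_{\tau-1}$. Compute rational vectors $p_v$ whose Gram matrix $Y'$ satisfies $\|Y'-Y_{\tau-1}\|_F\le1$.
\item Find $Z^+$ and $Z^-$ by Claim~\ref{cl:separate}. Let $g$ be the sum of the flows $g^{uv}$ with $u\in Z^+$ and $v\in Z^-\setminus\{o\}$, each directed from $u$ to $v$.
\item Let $H^\tau=$ {\sc Eliminate}$(H,Z^+\cup Z^-,g)$.
\item Let $X_\tau=\cE_{H^\tau}+\epsilon\,\Id-\cE_D/\beta$ and $S_\tau=S_{\tau-1}+X_\tau$.
\end{enumerate}
\item Let $\bar H$ be the average of $H^1,\dots,H^R$. The weight of a pair is its average weight. Its walk is that of $H^\tau$, with $\tau$ chosen in proportion to the weight of the pair in $H^\tau$.
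\item Round each weight of $\bar H$ down to a multiple of $1/(64n(n+1))$, keeping the walks. Then add $1/(16n)$ to every weight $w(v,o)$, and a further $1/16$ to $w(s,o)$.
\end{enumerate}
\item \emph{Output:} The resulting link system $H^+$.
\end{itemize}}

\algbox{{\sc Algorithm Multicriteria-Path}:
\begin{itemize}
\item \emph{Input:} $G$, $s$, $t$, $c_1,\dots,c_\ell$ - a normalized instance.
\item
\begin{enumerate}
\item Let $c_0(e)=1/n$ for all $e$. Apply Lemma~\ref{lem:solve} to $c_0,\dots,c_\ell$. If it finds no fractional path, report that there is no solution.
\item Let $H_0$ have weight $w(v,o)=n$ for each $v\in V$, and no other links.
\item For $j=0,\dots,J-1$, let $H_{j+1}=$ {\sc Strengthen}$(H_j)$.
\item Let $H^*=$ {\sc Eliminate}$(H_J,\{s,t,o\},f)$, and let $W$ be its random walk from $s$ to $t$.
\item Sample $W$ until $c_i(W)\le\alpha$ for $i=0,\dots,\ell$. Erase the cycles of this sample.
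\end{enumerate}
\item \emph{Output:} An $s$-$t$ path of cost at most $\alpha$ under every criterion.
\end{itemize}}

Three remarks are in order.
\begin{enumerate}
\item Every simple path has $c_0$-cost at most $1$, so a report in Step 1 is correct. The function $c_0$ serves only to bound the time needed to sample $W$.
\item Steps 2--4 never look at the costs. The distribution they produce is good for every admissible cost function.
\item We use that $G$ is undirected in two places: to reverse walks in {\sc Eliminate}, and to direct the flows $g^{uv}$ in {\sc Strengthen}.
\end{enumerate}

We now analyze one phase, and then the whole algorithm.

\begin{claim}\label{cl:average}
In {\sc Strengthen}, $\cE_{\bar H}(\phi)+2\epsilon|\phi|^2\ge\cE_D(\phi)/\beta$ for every test function $\phi$.
\end{claim}

\begin{proof}
Consider round $\tau$. The flow $g$ is within $x$, is conserved outside $Z^+\cup Z^-$, and sends a net amount $D(Z^+,Z^-)$ out of $Z^+$. Let $w'$ denote the weights of $H^\tau$. By Claims~\ref{cl:conserve}(b) and~\ref{cl:separate},
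\[
\langle Y',\cE_{H^\tau}\rangle=\sum_{\{u,v\}}w'(u,v)\,|p_u-p_v|^2\ge\tfrac12\rho^2D(Z^+,Z^-)\ge(Q-\epsilon\sigma)/\beta .
\]
Since $\langle Y',\Id\rangle=\sigma$ and $\langle Y',\cE_D\rangle=Q$, it follows that $\langle Y',X_\tau\rangle\ge0$.

By Claim~\ref{cl:conserve}(a), $|H^\tau|\le n^2$. The Frobenius norm of a positive semidefinite matrix is at most its trace, so $\|X_\tau\|_F\le2n^2+1+2n\le4n^2$. Hence $\langle Y_{\tau-1},X_\tau\rangle\ge-4n^2$.

The matrix $S_{\tau-1}+Y_{\tau-1}$ is positive semidefinite, and $\|Y_\tau\|_F$ is the distance from $S_\tau$ to the positive semidefinite cone. Therefore
\[
\|Y_\tau\|_F^2\le\|X_\tau-Y_{\tau-1}\|_F^2\le\|Y_{\tau-1}\|_F^2+8n^2+16n^4\le\|Y_{\tau-1}\|_F^2+25n^4 .
\]
So $\|Y_R\|_F\le5n^2\sqrt R=\epsilon R$. This shows that $S_R/R+\epsilon\,\Id$ is positive semidefinite, which is the claim.
\end{proof}

\begin{lemma}\label{lem:phase}
The output $H^+$ of {\sc Strengthen} is strong, has $|H^+|\le n^2$, and has $\leak(H^+)\le\leak(H)/2+1/8$. If $H$ is $\delta$-light and $\bar\delta=\delta+4\theta\Gamma\beta<1$, then $H^+$ is $\bar\delta/(1-\bar\delta)$-light.
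\end{lemma}

\begin{proof}
Step 3 adds total weight $1/8$. The bounds on $|H^+|$ and $\leak(H^+)$ thus follow from Claim~\ref{cl:conserve}(a).

The Laplacian of the complete graph on $n+1$ nodes has norm $n+1$. So rounding lowers $\cE_{\bar H}(\phi)$ by at most $|\phi|^2/(64n)$, and
\begin{equation}\label{eq:plus}
\cE_{H^+}(\phi)\ge\cE_{\bar H}(\phi)+\frac{3|\phi|^2}{64n}+\frac{\phi(s)^2}{16}.
\end{equation}
By Claim~\ref{cl:average}, the right side is at least $\cE_D(\phi)/\beta+|\phi|^2/(32n)+\phi(s)^2/16$. As $\beta\ge32$, this is at least $T(\phi)/\beta$. So $H^+$ is strong.

Each $H^\tau$ is $\bar\delta/(1-\bar\delta)$-light by Lemma~\ref{lem:light}. Both $\Delta_{\bar H}$ and $\cE_{\bar H}$ are averages over $\tau$, so by Cauchy--Schwarz $\bar H$ is light with the same parameter. Finally, $\Delta_{H^+}\le\Delta_{\bar H}$ entrywise, and $\cE_{H^+}\ge\cE_{\bar H}$ by (\ref{eq:plus}). The bound therefore passes to $H^+$.
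\end{proof}

\begin{lemma}\label{lem:moment}
For any fractional path, the walk $W$ constructed in Steps 2--4 is defined, uses only edges with $x_e>0$, and satisfies $\E\,e^{\theta c(W)}\le2$ for every admissible $c$.
\end{lemma}

\begin{proof}
Edges enter walks only through flows within $x$, so only edges with $x_e>0$ are used.

The total demand is at most $n$, so $T(\phi)\le(2n+2)|\phi|^2\le\beta\,\cE_{H_0}(\phi)$. Thus $H_0$ is strong. It is $0$-light, and $|H_0|=\leak(H_0)=n^2$. By Lemma~\ref{lem:phase}, every $H_j$ is strong and
\[
\leak(H_J)\le n^2/2^J+1/4\le1/2 .
\]

Put $\gamma=4\theta\Gamma\beta=1/(8(J+1)^2)$. We show by induction that $H_j$ is $2j\gamma$-light. Suppose this holds for some $j\le J$. Then $\bar\delta=(2j+1)\gamma$ satisfies $\bar\delta\le1/2$ and $2\bar\delta^2\le\gamma$, so
\[
\bar\delta/(1-\bar\delta)\le\bar\delta+2\bar\delta^2\le2(j+1)\gamma .
\]
For $j<J$, Lemma~\ref{lem:phase} completes the induction step. For $j=J$, Lemma~\ref{lem:light} shows that $H^*$ is $2(J+1)\gamma$-light, and in particular $1$-light.

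Let $w^*$ denote the weights of $H^*$. By Claim~\ref{cl:conserve}, $\leak(H^*)\le1/4$ and $w^*(s,t)+w^*(s,o)\ge1/2$. Hence $w^*(s,t)\ge1/4$, and $W$ is defined. Now apply lightness with $\phi=\chi$ equal to $1$ on all of $V$. This gives
\[
2\,w^*(s,t)\,\bigl(\E\,e^{\theta c(W)}-1\bigr)\le\leak(H^*)\le1/4 ,
\]
and the bound follows.
\end{proof}

\begin{lemma}\label{lem:time}
Steps 2--4 take expected polynomial time. If $c_0$ is admissible, a sample of $W$ can be drawn in expected polynomial time.
\end{lemma}

\begin{proof}
There are $JR+1$ calls to {\sc Eliminate}. For each we store the digraph and compute $N$ by inverting $\Lambda$ exactly. The weights of every $H_j$ are multiples of $1/(64n(n+1))$ and are at most $n^2$, so bit lengths do not grow from phase to phase. Step 1(a) of {\sc Strengthen} needs only an approximate eigendecomposition.

To sample the walk of a link, choose the round $\tau$ and the direction of the excursion from the stored weights. To draw an excursion from $y$ to $z$, let $\phi$ be the indicator of $z$. Starting at $y$, repeatedly leave the current node by an arc $(u,v)$ chosen with probability proportional to its weight times $\phi^\to(v)$, and stop on reaching $Z$. The probabilities telescope, so each excursion is drawn with probability equal to its weight divided by $N(y,z)$. Then expand the link arcs of the excursion recursively.

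Links join distinct nodes, so every arc drawn contributes at least one edge to $W$. At each of the $J+1$ levels of the recursion, the number of arcs drawn is therefore at most the number of edges of $W$. That number is $n\,c_0(W)$, and its expectation is at most $n/\theta$ by Lemma~\ref{lem:moment}.
\end{proof}

By Lemma~\ref{lem:moment} and Markov's inequality, $\Pr[c_i(W)>\alpha]\le2e^{-\theta\alpha}\le1/(2\ell+2)$ for each $i$. So each sample in Step 5 succeeds with probability at least $1/2$. Erasing cycles increases no cost. Together with Lemmas~\ref{lem:solve} and~\ref{lem:time} and Claim~\ref{cl:minmax}, this proves our main result.

\begin{theorem}\label{thm:path}
The multicriteria $s$-$t$ path problem in undirected graphs, in budgeted or min-max form, has a randomized $O(\log^6n\log\ell)$-approximation algorithm that runs in expected polynomial time.
\end{theorem}

\section{Symmetric Norms and Steiner Trees}\label{sec:extensions}

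\subsection{Symmetric Norms}

For a nonnegative vector $y$, let $\Top_r(y)$ be the sum of its $r$ largest entries. We use Ky Fan's dominance theorem \cite{Bh97}: if $y,z\ge0$ and $\Top_r(z)\le\Top_r(y)$ for all $r$, then $z$ is no larger than $y$ in any monotone symmetric norm. The reduction to these sums follows Chakrabarty and Swamy \cite{CS19}.

\begin{theorem}\label{thm:norm}
Let a monotone symmetric norm on $\mathbb{R}^\ell$ be given by an evaluation oracle. In an undirected graph, we can find in expected polynomial time an $s$-$t$ path $P$ for which the norm of $(c_1(P),\dots,c_\ell(P))$ is within a factor $O(\log^6n\log\ell)$ of the minimum.
\end{theorem}

\begin{proof}
Let $P^*$ be an optimal simple path and $y$ its cost vector. We may assume $y\neq0$, since a path of cost zero is easy to find. For each power of two $r\le\ell$, let $b_r$ be the least number of the form $2^j$, $j\in\mathbb{Z}$, with $b_r\ge\Top_r(y)$. There are polynomially many candidates for $b_1$, and $b_{2r}\in\{b_r,2b_r\}$. So we can try all possible sequences $(b_r)$ and keep the best path found. Consider the correct sequence.

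Add variables $m_{r,i}(e)\in[0,c_i(e)x_e]$ to the relaxation. For edges with $x_e>0$, define
\[
c'_{r,i}(e)=m_{r,i}(e)/x_e,\qquad c''_r(e)=\sum_i\bigl(c_i(e)-c'_{r,i}(e)\bigr),
\]
and set both to $0$ on other edges. Require that $c_0$ and all the functions $(r/b_r)\,c'_{r,i}$ and $c''_r/b_r$ be admissible. Admissibility involves a cost function only through the products $c(e)x_e$. These requirements are therefore linear and semidefinite constraints on $(x,D,m)$.

To see that they can be met, take the fractional path of Claim~\ref{cl:pairing} for $P^*$. Let $m_{r,i}(e)=c_i(e)x_e$ if $y_i\le b_r/r$, and $m_{r,i}(e)=0$ otherwise. Fewer than $r$ indices have $y_i>b_r/r$, so $c''_r(P^*)\le\Top_r(y)\le b_r$. Each listed function thus costs at most $1$ on $P^*$, and we can find a solution as in Lemma~\ref{lem:solve}.

Now run Steps 2--5 with the $O(\ell\log\ell)$ listed functions. For some $\alpha'=O(\log^6n\log\ell)$, we obtain a path $P$ with $c'_{r,i}(P)\le\alpha'b_r/r$ and $c''_r(P)\le\alpha'b_r$ for all $r$ and $i$. Its cost vector $z$ satisfies $\Top_r(z)\le2\alpha'b_r\le4\alpha'\,\Top_r(y)$ whenever $r$ is a power of two. Hence $\Top_r(z)\le8\alpha'\,\Top_r(y)$ for all $r$, and the dominance theorem applies.
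\end{proof}

\subsection{Generalized Steiner Trees}

We merge clusters using Theorem~\ref{thm:path} as a subroutine, and balance the criteria by exponential weights as in \cite{AA+97}. The \emph{clusters} of an edge set $F$ are the components of $(V,F)$. A cluster is \emph{active} if it contains exactly one node of some given pair. In this subsection, $\alpha$ denotes the guarantee of Theorem~\ref{thm:path} for at most $n$ nodes and $\ell+1$ criteria.

\algbox{{\sc Algorithm Multicriteria-Steiner}:
\begin{itemize}
\item \emph{Input:} A normalized instance with $k$ pairs of nodes.
\item
\begin{enumerate}
\item Let $F=\emptyset$.
\item While the number $q$ of active clusters is positive, do
\begin{enumerate}
\item Let $\mu_i=2^{\lfloor c_i(F)/\alpha\rfloor}$ and $c_\mu=\sum_i\mu_ic_i/\sum_i\mu_i$.
\item Contract the clusters. For every two active clusters, run the algorithm of Theorem~\ref{thm:path} between them, with budget $1$ on each $c_i$ and budget $3/q$ on $c_\mu$.
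\item If some run returns a path, add one such path to $F$. Otherwise report that there is no solution.
\end{enumerate}
\end{enumerate}
\item \emph{Output:} The forest $F$, which connects every pair.
\end{itemize}}

We need the pairing property in its general form.

\begin{claim}[\cite{RM+93,MR+98}]\label{cl:treepair}
Any set of nodes of even size in a tree can be split into pairs whose connecting paths are edge-disjoint.
\end{claim}

\begin{claim}\label{cl:step}
If a generalized Steiner tree $F^*$ meets all the budgets, then in every iteration some run in Step 2(b) returns a path.
\end{claim}

\begin{proof}
After the contraction, $F^*$ connects each active cluster to another active cluster. Take a spanning forest of the contracted $F^*$. Any of its trees that contains an active cluster contains at least two. Leave out one active cluster from each tree that has an odd number. Claim~\ref{cl:treepair} then gives at least $q/3$ edge-disjoint paths between distinct active clusters. Each costs at most $1$ under every $c_i$. Since $c_\mu(F^*)\le1$, one of them has $c_\mu$-cost at most $3/q$.
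\end{proof}

\begin{claim}\label{cl:potential}
The output satisfies $c_i(F)=O(\alpha\log k\ell)$ for all $i$.
\end{claim}

\begin{proof}
Let $\Psi=\sum_i2^{c_i(F)/\alpha}$, so that initially $\Psi=\ell$. The path $P$ added in an iteration has $c_i(P)\le\alpha$ for all $i$, and $c_\mu(P)\le3\alpha/q$. Since $2^z\le1+z$ on $[0,1]$, the increase in $\Psi$ is at most
\[
\sum_i2\mu_i\,c_i(P)/\alpha\le(6/q)\sum_i\mu_i\le(6/q)\,\Psi .
\]
Each iteration merges at least two active clusters, so $q$ strictly decreases from an initial value of at most $2k$. At the end, $\Psi\le\ell\prod_{q=1}^{2k}(1+6/q)=\ell\,(2k)^{O(1)}$. Finally, $c_i(F)\le\alpha\log_2\Psi$.
\end{proof}

Claims~\ref{cl:minmax}, \ref{cl:step} and~\ref{cl:potential} give the following.

\begin{theorem}\label{thm:steiner}
The multicriteria generalized Steiner tree problem with $k$ pairs in undirected graphs, in budgeted or min-max form, has a randomized $O(\log^6n\,\log\ell\,\log k\ell)$-approximation algorithm that runs in expected polynomial time.
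\end{theorem}

\section{Concluding Remarks}\label{sec:concluding}

Paths and generalized Steiner trees in undirected graphs can be approximated within polylogarithmic factors in polynomial time, for any number of criteria. The proof has three ingredients:
\begin{enumerate}
\item Repeated pairing along an optimal path, which yields a convex constraint that the flow relaxation lacks.
\item An elimination step that preserves a spectral bound on exponential moments with almost no loss.
\item A sequence of phases that replaces artificial links to the ground by real walks.
\end{enumerate}

Our guarantees are weaker than the quasi-polynomial-time guarantee of \cite{LXZ24}, and we have made no attempt to reduce the degree of the running time. In the factor $\log^6n$, two logarithms come from the pairing, two from Claim~\ref{cl:separate}, and two from the phases. It would be interesting to narrow the gap to Fact~\ref{fact:hard}. The main question we leave open is whether directed graphs also admit a polylogarithmic approximation in polynomial time.

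\end{document}
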